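\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}^2}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\setlength\parskip{0.5em plus 0.1em minus 0.2em}

\title{Exotic diffeomorphisms of small simply-connected $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $2\CP \# 3\CPb$, with its standard smooth structure, has a diffeomorphism which is continuously isotopic to the identity but has infinite order up to smooth isotopy. This manifold has $b_2 = 5$, while the smallest closed simply-connected example previously known to us has $b_2 = 12$. More generally we treat $X = p\CP \# q\CPb$ for $p \ge 2$ even and $q > p$ (with $q \le 9$ if $p=2$, the other values of $q$ being known). We show that the Torelli group of $X$ surjects onto a free abelian group of infinite rank and that the mapping class group has finite index subgroups with arbitrarily large first Betti number. We also show that the space of positive scalar curvature metrics on $X$ has infinitely many components and that $X$ contains infinitely many exotic $(-1)$-spheres. The diffeomorphisms are obtained by moving a circle in a symplectic $4$-manifold with $b_1 = 1$ and then performing surgery on it.
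\end{abstract}

\maketitle

\section{Introduction}

For a closed, oriented, simply-connected smooth $4$-manifold $X$, write $M(X)$ for the group of orientation preserving diffeomorphisms modulo smooth isotopy. The Torelli group $T(X)$ is the kernel of the action of $M(X)$ on the lattice $L = H^2(X;\Z)$. Its elements are continuously isotopic to the identity \cite{qui,gghkp}, and the non-trivial ones are called {\em exotic diffeomorphisms}. As with exotic smooth structures, a basic problem is to find out how small a $4$-manifold can be and still carry one. See \cite{konsurvey} for a survey of the subject.

The first exotic diffeomorphisms were found by Ruberman \cite{rub1}. Baraglia and Konno showed that they exist on $p\CP \# q\CPb$ for even $p \ge 4$ and $q > 5p$ \cite{bk}. Examples with $q = 5p$ appear in the work of Baraglia \cite{bar} and Konno \cite{kon} on non-finitely generated mapping class groups. Konno and Lin found exotic diffeomorphisms on infinitely many stabilisations of any given $X$ \cite{kl}, and reducible examples with odd $b_+$ are given in \cite{bar2}. In the direction of small manifolds, Qiu \cite{qiu1} and Baraglia--Tomlin \cite{bt} reached $2\CP \# 10\CPb$. To our knowledge, no closed simply-connected example with $b_2 < 12$ has appeared. Our main result lowers this number to $5$. Let $\Z^\infty$ be the direct sum of countably many copies of $\Z$.

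\begin{theorem}\label{thm:main}
Let $X = p\CP \# q\CPb$, where $p \ge 2$ is even and $q > p$. If $p = 2$, assume that $q \le 9$. Then $T(X)$ surjects onto $\Z^\infty$. In particular, $2\CP \# 3\CPb$ has exotic diffeomorphisms of infinite order.
\end{theorem}

\begin{remark}
For $p=2$ and $q \ge 10$ the same conclusion is proved in \cite{bt}. It therefore holds for every even $p \ge 2$ and every $q > p$.
\end{remark}

The main idea of \cite{bar} is that the Seiberg--Witten invariants of the Torelli group are the restriction of a twisted homomorphism on $M(X)$, and that summing this over an invariant set of spin$^c$-structures produces an ordinary homomorphism. Applying this to congruence classes of spin$^c$-structures, we obtain information about the whole mapping class group.

\begin{theorem}\label{thm:virtual}
Let $X$ be as in Theorem \ref{thm:main}. For each $n \ge 1$ there is a finite index subgroup $G$ of $M(X)$, containing $T(X)$, and a homomorphism $G \to \Z^n$ under which $T(X)$ has image of rank $n$.
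\end{theorem}

The topological mapping class group behaves quite differently. It is $Aut(L)$, a lattice in $O(p,q)$ with Kazhdan's property (T), so all of its finite index subgroups have finite abelianisation.

Our last result gives two geometric consequences. Simply-connected examples of the first phenomenon were found by Ruberman \cite{rub2}, and of the second by Auckly--Kim--Melvin--Ruberman \cite{akmr}, in both cases on larger manifolds than $2\CP \# 3\CPb$.

\begin{theorem}\label{thm:geom}
Let $X$ be as in Theorem \ref{thm:main}.
\begin{itemize}
\item[(1)]{The space of positive scalar curvature metrics on $X$ has infinitely many path components.}
\item[(2)]{There are infinitely many embedded spheres of self-intersection $-1$ in $X$ which are topologically isotopic and have diffeomorphic complements, but no two of which are smoothly isotopic.}
\end{itemize}
\end{theorem}

The usual source of exotic diffeomorphisms is a pair of exotic simply-connected $4$-manifolds which become diffeomorphic after a connected sum with $S^2 \times S^2$. Our construction uses no exotic smooth structure. We start from a symplectic $4$-manifold $Y$ with $H_1(Y;\Z) = \Z$, whose fundamental group we never need to compute. Surgery on a circle $\gamma$ generating $H_1(Y;\Z)$ turns out to give the standard manifold $X$. Dragging $\gamma$ twice around an exceptional sphere of $Y$ induces a diffeomorphism of $X$, and the Seiberg--Witten invariant of this diffeomorphism equals that of $Y$, up to sign.

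Several of the ingredients are due to others. Diffeomorphisms induced by moving a circle go back to Wall \cite{wall}. The behaviour of Seiberg--Witten invariants under surgery on a circle was described by Ozsv\'ath--Szab\'o \cite{os}, and for families by Qiu \cite{qiu2}. The use of small perturbations when $b_+ = 2$ follows \cite{bt}. The manifold $Y$ is a blowup of a variant of the manifolds of Fintushel--Park--Stern \cite{fps}. We identify $X$ using the round handle argument of Baykur--Sunukjian \cite{bs}, which has its origin in work of Mandelbaum and Moishezon. That suitable surgeries on such tori lead to standard manifolds is a theme of \cite{fs}.

\begin{remark}
Another possible route to small examples is to apply the connected sum formulas of \cite{bk,bt} to the exotic manifolds of Akhmedov--Park \cite{ap}, and then to identify their stabilisations. We do not pursue this. Our argument says nothing when $q \le p$. In particular, we do not decide whether a closed simply-connected $4$-manifold with $b_2 \le 4$ can have an exotic diffeomorphism.
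\end{remark}

\subsection{Structure of the paper}

Section \ref{sec:sw} recalls the twisted homomorphism of \cite{bar} and reduces Theorems \ref{thm:main} and \ref{thm:virtual} to the non-vanishing of a single invariant. Section \ref{sec:surgery} computes the invariant of a diffeomorphism induced by a moving circle. Section \ref{sec:symp} constructs the symplectic manifolds and identifies the result of surgery on them. The theorems above are proved in Section \ref{sec:proofs}.

\section{One-parameter Seiberg--Witten invariants}\label{sec:sw}

Let $X$ be a closed, oriented, simply-connected smooth $4$-manifold. We identify spin$^c$-structures with characteristic elements of $L$. Those of expected dimension $-1$ form the set
\[
\mathcal{S} = \{ c \in L \; | \; c \text{ is characteristic and } c^2 = \sigma(X) + 4b_+(X) \}.
\]
We assume throughout that
\begin{equation}\label{equ:hyp}
\text{either } b_+(X) > 2, \quad \text{or } b_+(X) = 2 \text{ and } \sigma(X) + 8 > 0.
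\end{equation}
We write the Seiberg--Witten equations as $D_A \psi = 0$, $F_A^+ + i\eta = q(\psi)$, where $A$ is a connection on the determinant line bundle. Let $\Pi$ be the space of pairs $h = (g,\eta)$ consisting of a metric and a self-dual $2$-form. When $b_+(X) = 2$, we include in the definition of $\Pi$ the condition $\| \eta \|_{L^2} < 1$. In both cases $\Pi$ is contractible and invariant under diffeomorphisms.

The purpose of (\ref{equ:hyp}) is to exclude reducible solutions. If $b_+(X) > 2$, they do not occur in generic families of dimension at most $2$. If $b_+(X) = 2$, then $c^2 \ge 1$ for all $c \in \mathcal{S}$, and a reducible solution would satisfy
\begin{equation}\label{equ:red}
\| \eta \|_{L^2}^2 = \| F_A^+ \|_{L^2}^2 = 4\pi^2 c^2 + \| F_A^- \|_{L^2}^2 > 1.
\end{equation}
So in this case there are no reducibles anywhere in $\Pi$.

Fix an orientation of $H^+(X)$, and let $sgn_+(f) = \pm 1$ record whether a diffeomorphism $f$ preserves it. For generic $h_0,h_1 \in \Pi$ and $c \in \mathcal{S}$, let $SW_c(h_0,h_1)$ be the signed count of solutions over a generic path in $\Pi$ from $h_0$ to $h_1$. It is independent of the path and vanishes for all but finitely many $c$. Let $\mathcal{A}$ be the group of finitely supported functions $\mathcal{S} \to \Z$, on which $M(X)$ acts by $(fa)(c) = sgn_+(f)\, a(f^{-1}c)$.

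\begin{proposition}[{\cite[\textsection 2]{bar}}]\label{prop:cocycle}
For generic $h \in \Pi$, the formula $\phi(f)(c) = SW_c(h,f(h))$ defines a map $\phi : M(X) \to \mathcal{A}$ satisfying
\[
\phi(fg) = \phi(f) + f\phi(g).
\]
Its restriction to $T(X)$ is a homomorphism which does not depend on $h$.
\end{proposition}

In \cite{bar} it is assumed that $b_+(X) > 2$. This is used only to avoid reducibles along paths and homotopies of paths, so by (\ref{equ:red}) the proof applies under (\ref{equ:hyp}). For $t \in T(X)$ we write $SW_c(t) = \phi(t)(c)$. This is the signed count of solutions for the mapping torus of $t$, viewed as a family over $S^1$. Since $T(X)$ acts trivially on $\mathcal{A}$, Proposition \ref{prop:cocycle} also gives
\begin{equation}\label{equ:conj}
\phi(gtg^{-1}) = g\phi(t) \quad \text{for } g \in M(X),\ t \in T(X).
\end{equation}

\begin{proposition}\label{prop:reduce}
Let $X$ be as in Theorem \ref{thm:main}. Suppose that $SW_c(t) \neq 0$ for some $t \in T(X)$ and $c \in \mathcal{S}$. Then the conclusions of Theorems \ref{thm:main} and \ref{thm:virtual} hold for $X$.
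\end{proposition}
\begin{proof}
Note that (\ref{equ:hyp}) holds. We can write $X = X' \# (S^2 \times S^2)$ with $X'$ indefinite, so $M(X) \to Aut(L)$ is surjective by \cite{wall}. The class $c$ is non-zero because $L$ is odd. Its orbit is infinite, since by the Borel density theorem a finite index subgroup of $Aut(L)$ fixes no non-zero vector.

By (\ref{equ:conj}), every point of this orbit lies in the support of some element of $\phi(T(X))$. If $\phi(T(X))$ had finite rank, all its elements would be supported in a common finite set. Hence it has infinite rank. Being a subgroup of the countable free abelian group $\mathcal{A}$, it is isomorphic to $\Z^\infty$.

Next choose $t_1,\dots,t_n \in T(X)$ with $\phi(t_1),\dots,\phi(t_n)$ linearly independent. Choose $N$ so large that the union of their supports injects into $L/NL$. Let $G$ consist of those $f \in M(X)$ which act trivially on $L/NL$ and have $sgn_+(f) = 1$. This is a finite index subgroup containing $T(X)$. For $u \in L/NL$, set
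\[
SW_u(f) = \sum_{c' \in \mathcal{S}, \; c' \equiv u} \phi(f)(c').
\]
Summation over a congruence class is a $G$-invariant map $\mathcal{A} \to \Z$, so $SW_u : G \to \Z$ is a homomorphism by Proposition \ref{prop:cocycle}. By the choice of $N$, the matrix $(SW_u(t_i))$ has rank $n$. A suitable choice of $n$ of the $SW_u$ gives the required map $G \to \Z^n$.
\end{proof}

\section{Surgery on a moving circle}\label{sec:surgery}

Let $Y$ be a closed, oriented, smooth $4$-manifold with $H_1(Y;\Z) = \Z$. Let $e : S^1 \times D^3 \to Y$ be an embedding whose core circle $\gamma$ generates $H_1(Y;\Z)$, and let $V$ be the complement of the interior of its image. Then
\[
Y = V \cup (S^1 \times D^3), \quad \text{and we set} \quad X = V \cup (D^2 \times S^2).
\]
In this section we assume that $X$ is simply-connected and satisfies (\ref{equ:hyp}).

Some class in $H_3(Y;\Z)$ has intersection number $1$ with $\gamma$, so the sphere $\{pt\} \times S^2$ is null-homologous in $V$. It follows that the inclusions give isometries $H_2(Y;\Z) \cong H_2(V;\Z) \cong H_2(X;\Z)$. The second cohomology groups are torsion-free, and we use these isometries to identify spin$^c$-structures on the three manifolds. Since $b_1(Y) = 1$, each $c \in \mathcal{S}$ has expected dimension $0$ on $Y$. Since $b_+(Y) > 1$, the ordinary invariant $SW(Y,c)$ is defined.

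Now let $\{e_s\}_{s \in [0,1]}$ be a loop of embeddings $S^1 \times D^3 \to Y$ based at $e$. The core circles sweep out a torus, whose homology class we denote by $\tau \in H_2(Y;\Z)$. Choose an ambient isotopy $F_s$ of $Y$ with $F_0 = id$ and $F_s \circ e = e_s$. Then $F_1$ is the identity on the image of $e$, and we may arrange that it is the identity on a slightly larger neighbourhood. Extend $F_1|_V$ by the identity on $D^2 \times S^2$. The result is a diffeomorphism $t$ of $X$, which we say is {\em induced} by the loop. It lies in $T(X)$ because $F_1$ acts trivially on $H_2(Y;\Z)$.

\begin{theorem}\label{thm:formula}
For each $c \in \mathcal{S}$ there is a sign $\epsilon = \pm 1$, independent of the loop, such that
\[
SW_c(t) = \epsilon \, \frac{\langle c, \tau \rangle}{2} \, SW(Y,c).
\]
\end{theorem}

We first recall the gluing theorem that we need. Give $S^1 \times S^2$ a product metric with round second factor. Let $C$ be $S^1 \times D^3$ or $D^2 \times S^2$, with a metric of positive scalar curvature which is cylindrical near the boundary. The spin$^c$-structure $c$ has trivial Chern class on $S^1 \times S^2$ and on $C$. Let $J$ and $J_C$ be the corresponding spaces of flat spin$^c$-connections modulo gauge. Thus $J$ is a circle, and taking the holonomy of the determinant line bundle around $S^1$ is a double cover $J \to U(1)$. Restriction $J_C \to J$ is a diffeomorphism for $C = S^1 \times D^3$. For $C = D^2 \times S^2$ it is the inclusion of a point $j_0$.

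Consider the mapping torus of $F_1|_V$ as a family over $S^1$. Equip it with fibrewise metrics which are cylindrical near the boundary, and with perturbations supported in the interior. Attach cylindrical ends, and let $\mathcal{M}_V$ be the families moduli space of finite energy solutions. Taking limits along the end gives a map $\partial : \mathcal{M}_V \to J$. For $R > 0$, let $\mathcal{M}(C,R)$ be the moduli space of the closed family with fibre
\[
V \cup ([0,R] \times S^1 \times S^2) \cup C,
\]
with no perturbation outside $V$.

\begin{proposition}\label{prop:glue}
Suppose that $\mathcal{M}_V$ is regular and contains no reducibles, and that $\partial$ is transverse to $J_C \to J$. Then $\mathcal{M}_V$ is compact. For large $R$, the space $\mathcal{M}(C,R)$ is regular, contains no reducibles, and is diffeomorphic to $\mathcal{M}_V \times_J J_C$. This diffeomorphism preserves orientations up to an overall sign independent of the family. As $R \to \infty$, the glued solutions converge on $C$ to the corresponding flat connections.
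\end{proposition}

This is the unobstructed case of the gluing theorem for Seiberg--Witten moduli spaces \cite[Chapter 4]{nic}. It is applied to these two manifolds $C$ in \cite{os} and, for families, in \cite{qiu2}. The adaptation of \cite{nic} to families is described in \cite{bk}. We recall why the situation is unobstructed. By the Weitzenb\"ock formula, all solutions on $S^1 \times S^2$ are reducible and flat, with invertible Dirac operator. They form the single Morse--Bott critical manifold $J$, on which the Chern--Simons--Dirac functional is constant. So no energy can be lost along the neck. The intersection form of $C$ vanishes and its scalar curvature is positive. Hence the finite energy solutions on $C$ are the points of $J_C$, and their Dirac operators have no kernel or cokernel. The only remaining obstruction is the failure of transversality in $J$, which we have excluded. The parameter affects the equations only on a compact part of $V$, so it does not enter the estimates on the neck. The value of $b_+$ matters only for the hypothesis that there are no reducibles.

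\begin{proof}[Proof of Theorem \ref{thm:formula}]
Choose the perturbations on $V$ generically, with $L^2$-norm less than $1$. If $b_+(X) > 2$, there are no reducibles in $\mathcal{M}_V$ by genericity. If $b_+(X) = 2$, there are none by (\ref{equ:red}), which also holds for finite energy solutions on the cylindrical end manifold. Thus $\mathcal{M}_V$ is a closed oriented $1$-manifold, and we may assume that $j_0$ is a regular value of $\partial$.

First take $C = D^2 \times S^2$. The closed family is the mapping torus of $t$, and its metrics and perturbations lie in $\Pi$ for every $R$. By Proposition \ref{prop:glue}, $SW_c(t)$ is the signed count of $\partial^{-1}(j_0)$, up to a fixed sign. That is,
\begin{equation}\label{equ:deg1}
SW_c(t) = \pm \deg(\partial).
\end{equation}

Next take $C = S^1 \times D^3$. The closed family is the mapping torus of $F_1 : Y \to Y$, and its moduli space $\mathcal{M}_Y$ is diffeomorphic to $\mathcal{M}_V$. Let $Hol : \mathcal{M}_Y \to U(1)$ be the holonomy of the determinant line bundle around $\gamma$. For large $R$, this map is uniformly close to the composition of $\partial$ with the double cover $J \to U(1)$. Therefore
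\begin{equation}\label{equ:deg2}
\deg(Hol) = \pm 2 \deg(\partial).
\end{equation}

We compute $\deg(Hol)$ by using $F_s^{-1}$ to identify the mapping torus of $F_1$ with $S^1 \times Y$. The metrics and perturbations become a loop $h_s$ of such data on $Y$. The circle $\gamma$ becomes the loop of circles $\gamma_s = F_s^{-1}(\gamma)$, which sweeps out the class $-\tau$. The map $Hol$ becomes
\[
(s,[A,\psi]) \mapsto Hol_{\gamma_s}(A).
\]
This expression makes sense for all configurations, whatever the metric and perturbation. Choose a generic homotopy from $h_s$ to a constant generic loop $h$, through perturbations of norm less than $1$ if $b_+ = 2$. As in Section \ref{sec:sw}, it meets no reducibles. It therefore gives a compact oriented cobordism from $\mathcal{M}_Y$ to $S^1 \times \mathcal{M}(Y,c,h)$, over which $Hol$ extends. For a fixed connection $A$, the degree of $s \mapsto Hol_{\gamma_s}(A)$ is the Chern number of the determinant line bundle on the swept torus, up to a fixed sign. Summing over the points of $\mathcal{M}(Y,c,h)$ gives
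\[
\deg(Hol) = \pm \langle c,\tau \rangle \, SW(Y,c).
\]
Together with (\ref{equ:deg1}) and (\ref{equ:deg2}), this proves the formula. None of the signs depends on the loop.
\end{proof}

\section{Symplectic $4$-manifolds with $b_1 = 1$}\label{sec:symp}

The goal of this section is the following result.

\begin{theorem}\label{thm:Z}
For each even $p \ge 2$ there is a closed symplectic $4$-manifold $Z$ and a framed circle $\gamma \subset Z$ such that:
\begin{itemize}
\item[(1)]{$H_1(Z;\Z) = \Z$ is generated by $\gamma$, and $b_+(Z) = b_-(Z) = p$.}
\item[(2)]{If $Z_\gamma$ denotes the result of surgery on $\gamma$, then $Z_\gamma \# \CPb$ is diffeomorphic to $p\CP \# (p+1)\CPb$.}
\end{itemize}
\end{theorem}

Put $g = p/2 + 1$. Let $\Sigma = H_1 \cup H_2$ be a genus $2$ surface, split into two one-holed tori. Let $\Sigma'$ be a genus $g$ surface, obtained by attaching one-holed tori $H'_1,\dots,H'_g$ to a sphere with $g$ holes. In each $H_i$ choose simple closed curves $a_i,b_i$ meeting transversally in one point, and choose $x_j,y_j \subset H'_j$ similarly.

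We place two disjoint tori in the interior of each block $H_i \times H'_j$. Denote the chosen curves in one factor of the block by $(u,v)$ and those in the other factor by $(w,w^*)$, according to the following table.
\[
\begin{array}{l|c|c}
\text{block} & (u,v) & (w,w^*) \\ \hline
H_1 \times H'_1 & (a_1,b_1) & (x_1,y_1) \\
H_1 \times H'_j, \ j \ge 2 & (x_j,y_j) & (a_1,b_1) \\
H_2 \times H'_j, \ j \ge 2 & (a_2,b_2) & (x_j,y_j) \\
H_2 \times H'_1 & (x_1,y_1) & (a_2,b_2)
\end{array}
\]
The two tori are $u \times w'$ and $v \times w''$, where $w',w''$ are disjoint parallel copies of $w$. (We reorder the factors where necessary.) They are Lagrangian for a product symplectic form, and the Lagrangian framing is the product framing.

For each torus let $\mu$ be its meridian. Let $\lambda$ be the push-off, in the product framing, of $u$ for the first torus and of $v$ for the second. We consider three ways of regluing a tubular neighbourhood, in which the curve bounding a disc is $\mu$, $\mu + \lambda$ or $\lambda$. The first does nothing. The second is a Luttinger surgery and preserves the existence of a symplectic structure \cite{adk}. We call the third {\em $0$-surgery}. Each of them is the product of a Dehn filling with the circle $w$.

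Let $T_1 = a_1 \times x'_1$ be the first torus in $H_1 \times H'_1$. Define $Z$ by performing Luttinger surgery on all the tori except $T_1$. Let $\gamma$ be the circle $a_1 \times \{pt\} \subset T_1$ with the product framing. For a set $I$ of tori other than $T_1$, define $Z_I$ by performing $0$-surgery on $T_1$ and on the tori in $I$, and Luttinger surgery on the rest.

Let $W$ be the complement of all the tori in $\Sigma \times \Sigma'$. The curves $a_i,b_i,x_j,y_j$ determine free homotopy classes in $W$, by taking their products with a point of the other factor lying outside the interiors of the one-holed tori. We denote these classes by the same letters.

\begin{lemma}\label{lem:curves}
In each block the following holds in $W$. The curves $\lambda$ of the two tori are freely homotopic to $u$ and $v$. The meridian of $u \times w'$ is a commutator of two loops freely homotopic to $v$ and $w^*$. The meridian of $v \times w''$ is a commutator of two loops freely homotopic to $u$ and $w^*$.
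\end{lemma}
\begin{proof}
Write the block as $H \times H'$, with $u,v \subset H$ and $w,w^* \subset H'$. A point of $H'$ outside the closed annulus bounded by $w' \cup w''$ can be moved to $\partial H'$ without crossing $w' \cup w''$. A point of $H \setminus (u \cup v)$ can be moved to $\partial H$ without crossing $u \cup v$. The first observation proves the claim about $\lambda$.

Let $\tilde{v}$ be a parallel copy of $v$. The torus $\tilde{v} \times w^*$ meets $u \times w'$ transversally in one point and misses all the other tori. So the meridian of $u \times w'$ is a commutator of two generators of this punctured torus. By the two observations, these generators are freely homotopic to $v$ and $w^*$. The other meridian is treated in the same way.
\end{proof}

\begin{lemma}\label{lem:sc}
Each $Z_I$ is simply-connected.
\end{lemma}
\begin{proof}
The group $\pi_1(Z_I)$ is a quotient of $\pi_1(W)$. Hence it is normally generated by the meridians and the curves $a_i,b_i,x_j,y_j$. For either kind of surgery, if $\mu$ is null-homotopic in $Z_I$ then so is $\lambda$. We apply Lemma \ref{lem:curves} repeatedly.

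The $0$-surgery on $T_1$ kills $a_1$. In $H_1 \times H'_1$, the meridian of the second torus is then trivial, so $b_1$ is trivial. It follows that the meridian of $T_1$ is trivial as well. In any block, once $w^*$ is trivial, so are both meridians, and hence so are $u$ and $v$. Thus $b_1 = 1$ disposes of the blocks $H_1 \times H'_j$ with $j \ge 2$, and kills $x_j,y_j$. Then $y_j = 1$ disposes of the blocks $H_2 \times H'_j$ with $j \ge 2$, and kills $a_2,b_2$. Finally $b_2 = 1$ disposes of $H_2 \times H'_1$ and kills $x_1,y_1$.
\end{proof}

\begin{lemma}\label{lem:round}
The diffeomorphism type of $Z_I \# (S^2 \times S^2) \# \CPb$ is independent of $I$, and is that of $Z_\gamma \# \CPb$.
\end{lemma}
\begin{proof}
Suppose that $P$ and $P'$ differ by regluing one torus, using two slopes in the $(\mu,\lambda)$-torus with intersection number $\pm 1$. Then $P'$ is obtained from $P$ by an integral Dehn surgery multiplied by $S^1$. The trace is a round handle $S^1 \times D^2 \times D^2$ attached to $P \times [0,1]$. Dividing $S^1$ into two arcs decomposes it into a $2$-handle and a $3$-handle. The level between these handles is obtained from $P$ by surgery on the core circle of the Dehn filling. Turning the cobordism over, it is also obtained from $P'$ by surgery on a circle.

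Surgery on a circle in a simply-connected $4$-manifold is connected sum with one of the two $S^2$-bundles over $S^2$. These two bundles become diffeomorphic after connected sum with $\CPb$. By Lemma \ref{lem:sc}, the first claim follows by changing the slopes $\mu + \lambda$ to $\lambda$ one at a time. For the second claim take $P = Z$ and $P' = Z_\emptyset$. The slopes are $\mu$ and $\lambda$ on $T_1$, and the middle level is $Z_\gamma$.
\end{proof}

It remains to identify the manifold $Z_{all}$ obtained by $0$-surgery on every torus.

\begin{lemma}\label{lem:3d}
Let $H$ be a one-holed torus with curves $u,v$ meeting transversally once. Let $s',s'' \in S^1$ be distinct, and let $D_1 \subset S^1$ be a closed arc missing both. Let $Q$ be obtained from $H \times S^1$ by Dehn surgery on $u \times \{s'\}$ and $v \times \{s''\}$, with the surface framings. Then there are $2$-handles $h_u,h_v \subset Q$, attached along $u$ and $v$ at opposite ends of $H \times D_1$, and a diffeomorphism $Q \to D^2 \times S^1$ which is the identity on the boundary and carries $(H \times D_1) \cup h_u \cup h_v$ to $D^2 \times D_1$.
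\end{lemma}
\begin{proof}
The surgery on $u \times \{s'\}$ amounts to cutting along $H \times \{s'\}$, attaching a $2$-handle along $u$ to each side, and gluing the two resulting discs. The same holds for $v$. So $Q$ is a union of two pieces glued along two discs. Each piece is $H \times [0,1]$ with a $2$-handle attached along $u$ at one end and along $v$ at the other. Since $u$ and $v$ meet once, each piece is $D^2 \times [0,1]$ relative to $\partial H \times [0,1]$. This gives the diffeomorphism. To obtain $h_u$ and $h_v$, take the piece containing $H \times D_1$ and shrink its interval factor to $D_1$.
\end{proof}

\begin{lemma}\label{lem:block}
Perform $0$-surgery on the four tori in $\Sigma \times H'_j$. The result is diffeomorphic, relative to its boundary, to $\Sigma \times D^2$ with surgery performed on two circles $a_i \times \{pt\}$ and $b_i \times \{pt'\}$. Here $i = 1$ if $j = 1$, and $i = 2$ otherwise.
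\end{lemma}
\begin{proof}
Cap off $H'_j$ with a disc $D$ to obtain a torus $\widehat{H}' = S^1 \times S^1$. Choose coordinates in which $x_j$ is parallel to the second circle and $D = D_1 \times D_2$ is a product of arcs. Let $H$ be the half of $\Sigma$ other than $H_i$, and let $\widehat{H}$ be the torus obtained by capping it off.

Two of the four tori lie in $H_i \times H'_j$ and have $(u,v) = (a_i,b_i)$. Perform these two surgeries first. By Lemma \ref{lem:3d} multiplied by $S^1$, they turn $\Sigma \times \widehat{H}'$ into $\widehat{H} \times \widehat{H}'$, leaving $H \times \widehat{H}'$ unchanged. Moreover, $\widehat{H} \times D$ corresponds to
\[
B = (\Sigma \times D) \cup (h_u \times D_2) \cup (h_v \times D_2).
\]
This is $\Sigma \times D$ with $4$-dimensional $2$-handles attached along copies of $a_i$ and $b_i$.

The other two tori lie in $\widehat{H} \times H'_j$ and have $(u,v) = (x_j,y_j)$. Apply Lemma \ref{lem:3d} again, with the roles of the factors exchanged. These two surgeries turn $\widehat{H} \times H'_j$ into $\widehat{H} \times D^2$, relative to the boundary.

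The closed manifold obtained from all four surgeries is therefore the double of $\widehat{H} \times D$, which is the double of $B$. This double is $\Sigma \times S^2$ with surgery performed on the attaching circles of the two handles. The identification is the identity on $\Sigma \times D$, once $D$ is shrunk slightly. Removing $\Sigma \times D$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z}]
By Lemma \ref{lem:curves} the meridians are null-homologous in $W$. Hence $H_1(W;\Z)$ is free on $a_i,b_i,x_j,y_j$. The Luttinger surgeries kill exactly the basis elements other than $a_1$. So $H_1(Z;\Z) = \Z$ is generated by $\gamma$. Torus surgeries preserve Euler characteristic and signature, so $\chi(Z) = 4g-4 = 2p$ and $\sigma(Z) = 0$. This proves (1).

By Lemma \ref{lem:block}, $Z_{all}$ is obtained from $\Sigma \times S^2$ by surgery on $2g$ circles. They are one copy of each of $a_1,b_1$ and $g-1$ copies of each of $a_2,b_2$. Now $\Sigma \times S^2$ bounds $\Sigma \times D^3$, which has one $0$-handle, four $1$-handles and one $2$-handle. Attaching $2$-handles along one copy of each of $a_1,b_1,a_2,b_2$ cancels the $1$-handles. So these four surgeries produce an $S^2$-bundle over $S^2$. Each of the remaining $2g-4$ surgeries takes place in a simply-connected manifold and adds another such summand.

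Thus $Z_{all}$ is a connected sum of $2g-3 = p-1$ sphere bundles over $S^2$. By Lemma \ref{lem:round},
\[
Z_\gamma \# \CPb \cong Z_{all} \# (S^2 \times S^2) \# \CPb \cong p\CP \# (p+1)\CPb. \qedhere
\]
\end{proof}

\section{Exotic diffeomorphisms}\label{sec:proofs}

Let $p,q$ be as in Theorem \ref{thm:main}, and let $(Z,\gamma)$ be as in Theorem \ref{thm:Z}. Let $Y$ be the symplectic blowup of $Z$ at $q-p \ge 1$ points away from $\gamma$. Surgery on $\gamma \subset Y$ gives
\[
X = Z_\gamma \# (q-p)\CPb \cong p\CP \# q\CPb.
\]
So the assumptions of Section \ref{sec:surgery} are satisfied. The canonical class $K$ of $Y$ has
\[
K^2 = 2\chi(Y) + 3\sigma(Y) = 5p - q = \sigma(X) + 4b_+(X),
\]
hence $K \in \mathcal{S}$. Since $b_+(Y) = p > 1$, Taubes' theorem gives $SW(Y,K) = \pm 1$ \cite{tau}. Let $E \subset Y$ be one of the exceptional spheres. It satisfies $\langle K,[E] \rangle = -1$. It is disjoint from $\gamma$, so it also lies in $X$.

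\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:virtual}]
Start with the constant loop of circles at $\gamma$, regarded as a map $S^1 \times S^1 \to Y$. Modify it on a small disc, by connecting it to $E$, so that it represents $[E]$. In a generic one-parameter family of maps from a circle to a $4$-manifold, every map is an embedding. So we obtain a loop of embedded circles based at $\gamma$ which sweeps out $[E]$.

There are two homotopy classes of normal framings of $\gamma$. Hence this loop, traversed twice, lifts to a loop of embeddings $e_s : S^1 \times D^3 \to Y$ based at the given framed circle. It has $\tau = 2[E]$. Let $t \in T(X)$ be the induced diffeomorphism. By Theorem \ref{thm:formula},
\begin{equation}\label{equ:value}
SW_K(t) = \epsilon \, \langle K,[E] \rangle \, SW(Y,K) = \pm 1.
\end{equation}
In particular $t$ has infinite order in $T(X)$. Both theorems now follow from Proposition \ref{prop:reduce}.
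\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
(1) The manifold $X$ has a metric $g_0$ of positive scalar curvature, being a connected sum of copies of $\CP$ and $\CPb$. Suppose that $g_0$ and $t^n(g_0)$ are joined by a path of such metrics. For small generic perturbations along this path, there are no irreducible solutions by the Weitzenb\"ock formula. There are no reducible solutions by (\ref{equ:hyp}). Hence $SW_K(t^n) = 0$, and (\ref{equ:value}) gives $n = 0$. So the metrics $t^n(g_0)$, $n \in \Z$, lie in different path components.

(2) The spheres $t^n(E)$ have diffeomorphic complements. They are topologically isotopic, since $t$ is continuously isotopic to the identity. It suffices to show that $t^n(E)$ is not smoothly isotopic to $E$ when $n \neq 0$.

Let $r$ be the reflection in $E$. It is supported in an arbitrarily small neighbourhood of $E$ and sends $[E]$ to $-[E]$. We regard it as a diffeomorphism of both $Y$ and $X$. Then $rtr^{-1}$ is induced by the loop $r \circ e_s$, which has $\tau = -2[E]$. By Theorem \ref{thm:formula},
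\begin{equation}\label{equ:anti}
SW_K(rt^nr^{-1}) = -SW_K(t^n).
\end{equation}

Suppose that $t^n(E)$ is smoothly isotopic to $E$. Then $t^n$ is isotopic to a diffeomorphism preserving $E$. This diffeomorphism preserves the orientation of $E$, because it acts trivially in homology. The group of orientation preserving diffeomorphisms of $S^2$ is connected, and so is the group of orientation preserving automorphisms of the normal bundle of $E$ covering the identity. So after a further isotopy we can assume that $t^n$ is the identity near $E$. It then commutes with $r$. By (\ref{equ:anti}) we get $SW_K(t^n) = 0$, and therefore $n = 0$.
\end{proof}

\begin{remark}
The argument for (\ref{equ:anti}) applies to every $c \in \mathcal{S}$, so $r\phi(t) = -\phi(t)$ by (\ref{equ:conj}). Since $sgn_+(r) = 1$, the sum of $\phi(t)$ over any $Aut(L)$-invariant subset of $\mathcal{S}$ is zero. These are the sums used in \cite{bar}. This is why we pass to congruence subgroups in Theorem \ref{thm:virtual}.
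\end{remark}

\end{document}
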